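\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\s}{\mathbf{s}}
\begin{document}
\title[Large singular sets]{Singular sets of almost full dimension for smooth uniformly elliptic equations in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq4$, we construct viscosity solutions of smooth uniformly elliptic equations $F(D^2u)=0$ whose singular sets have Hausdorff dimension arbitrarily close to $n$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the size of the singular set for viscosity solutions of
\begin{equation}
F(D^2u)=0, \label{eq}
\end{equation}
where $F$ is a smooth function on the space $\mathcal S_n$ of symmetric $n\times n$ matrices. We assume that $F$ is uniformly elliptic, that is, $C^{-1}I\leq DF\leq CI$ for some $C$. No convexity is assumed.

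Beyond dimension two, interior Hessian estimates usually rest on the convexity of $F$ or of its level set. The special Lagrangian equation is a model case. Warren and Yuan [WY] for $n=3$, and then Wang and Yuan [WdY2] for all $n$, proved Hessian estimates at the phases where its level set is convex. At the other phases there are singular solutions [NV2], [WdY1], [MS], along which the ellipticity degenerates.

Under uniform ellipticity, the substitute for a Hessian estimate is the partial regularity theorem of Armstrong, Silvestre and Smart [ASS], which builds on Savin [S]. If $DF$ is uniformly continuous, then a viscosity solution of (\ref{eq}) is $C^{2,\alpha}$ outside a closed set of Hausdorff dimension at most $n-\epsilon$. Here $\epsilon>0$ depends only on $n$ and the ellipticity constants. We show that this theorem is qualitatively optimal from dimension four on.

\begin{theorem}\label{T1}
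Let $n\geq4$ and $d<n$. There are a uniformly elliptic $F\in C^\infty(\mathcal S_n)$ with bounded derivatives of every positive order, a viscosity solution $u$ of (\ref{eq}) in $B_1\subset\R^n$, and a relatively closed set $\Sigma\subset B_1$ with
\[
\dim_{\mathcal H}\Sigma>d,
\]
such that $u$ is smooth outside $\Sigma$ and is twice differentiable at no point of $\Sigma$.
\end{theorem}

Theorem \ref{T1} follows from a more precise statement in dimension four.

\begin{theorem}\label{T2}
Theorem \ref{T1} holds for $n=4$ with a self-similar Cantor set $\Sigma$, and with a solution $u\in C^1(\overline{B}_1)$ which equals a cubic polynomial near $\partial B_1$. No $C^2$ function touches $u$ from above or from below at a point of $\Sigma$.
\end{theorem}

Consequently, for each $n\geq4$ the best exponent $\epsilon$ in [ASS] tends to zero as the ellipticity ratio grows. The singular set obeys no codimension bound depending on $n$ alone. This is in contrast with $C^{1,1}$ solutions of the special Lagrangian equation, whose singular sets have codimension at least five; see [BOS].

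In dimension two, solutions of (\ref{eq}) are classical by Nirenberg [N]. The same is true for convex or concave $F$ by the Evans--Krylov theorem, while in general solutions are $C^{1,\alpha}$; see [CC]. Nadirashvili and Vl\u{a}du\c{t} [NV1] found a nonclassical solution in dimension twelve, and the dimension was lowered to five in [NTV], [NV3]. These solutions are homogeneous, and adding variables to them gives singular sets of dimension at most $n-5$. In dimension four, homogeneous solutions of order two which are analytic outside the origin are quadratic [NV4], and the regularity question in dimensions three and four is listed as open in [C2]. Chu [C1] recently showed that the bound of [ASS] fails when the differentiability assumption on $F$ is dropped. Our operators satisfy that assumption.

Here is the idea of the construction. As in [NV1], it is enough to find a function such that the difference of any two of its Hessians is uniformly indefinite; the equation is found afterwards. We start from a cubic polynomial and modify it so that a cubic reappears in about $N^2$ cells of size $1\times1\times N^{-1}\times N^{-1}$, with amplitude $N^{-1}$. The scale of the Hessian then gains a factor $N$ in the two thin directions and loses a factor $N$ in the two long ones. We exchange the two pairs of directions and repeat. In dimension four the powers of $N$ cancel, while the cells fill a fraction of the volume independent of $N$. A partial Lewy rotation in each cell supplies a large constant gain, which outweighs all constant losses. The main difficulty is that the Hessians in all the cells must satisfy one equation. We arrange that the cubics in different cells differ by quadratic polynomials with few parameters, and we carry these parameters through the whole construction.

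Producing a large Hessian by rotating a gradient graph to a nearly vertical position is the method of [NV2], [WdY1] and [MS]. The use of fast one dimensional oscillations on a saddle background is borrowed from convex integration, in particular from the examples of Le, Sun and Tran [LST] for linear equations.

Our operators are not required to be rotation invariant. The cancellation above needs two thin directions, and we do not know whether Theorem \ref{T1} holds for $n=3$.

\textbf{Notation.} Points of $\R^4$ are $p=(x_1,x_2,t,w)$, with $x=(x_1,x_2)$ and $y=(x_1,x_2,t)$. Set
\[
Q=\tfrac12(x_1^2-x_2^2),\qquad P_0=x_1x_2t+\tfrac12x_1w^2,\qquad P=P_0+\tfrac12tw^2,
\]
and $J=D^2Q$, $Z=D^2(tw)$. We write $f_1(M)=M_{11}$, $f_2(M)=-M_{22}$, and $f_i[u]=f_i(D^2u)$. A statement about $f_i$ is meant for both $i=1,2$. A matrix is indefinite if it has eigenvalues of both signs, and semidefinite otherwise. Two facts are used throughout: $M$ is indefinite if $f_1(M)f_2(M)>0$, and $M_{ij}^2\leq M_{ii}M_{jj}$ if $M$ is semidefinite. The letters $c,C$ denote positive constants which depend only on parameters already fixed.

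\section{Preliminaries}

\subsection{Hyperbolic families}

We work with smooth functions $u(p,\s)$ depending on parameters $\s$, which we call labels. Put $H=D_p^2u$. An \emph{increment} of $H$ on a set of pairs $(p,\s)$ is one of the following:
\begin{itemize}
\item a difference $H(p,\s)-H(p',\s')$ at two distinct pairs, in which case $\delta p=p-p'$, $\delta\s=\s-\s'$, and so on;
\item a derivative of $H$ in a nonzero direction $(\delta p,\delta\s)$, where labels that range over a finite set are held fixed.
\end{itemize}
The family is \emph{hyperbolic} on the set if all increments are indefinite. We write the proofs for differences. They apply to derivatives on taking $(p',\s')=(p,\s)$. The family is \emph{nondegenerate} at $p$ if the derivative of $H$ at $(p,0)$ in every nonzero direction $(\delta p,\delta\s)$ is indefinite.

\begin{lemma}\label{Lbasic}
(a) Let $L$ be a linear map with $L(v)$ indefinite for $v\neq0$. If $L(v)+E$ is semidefinite, then $|v|\leq C|E|$. The constant is uniform on compact sets of such maps.

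(b) Hyperbolicity on a compact convex set persists under $C^1$-small perturbations of $H$.

(c) Let $u(\cdot,0)$ be hyperbolic on a closed ball, and let $|H(p,\s)-H(p,0)|\leq C|\s|$. Suppose that all derivatives, and all differences with $|\delta p|\leq c$, are indefinite. Then $u$ is hyperbolic for $|\s|\leq s_0$, where $s_0$ depends only on $u(\cdot,0)$, $c$ and $C$. The supposition holds, for small $c$ and $\s$, near any compact set on which $u$ is nondegenerate.
\end{lemma}

\begin{proof}
By compactness, $L(v)$ has an eigenvalue above $c|v|$ and one below $-c|v|$. This gives (a). For (b) and (c), apply (a) to nearby pairs, and use compactness for the other pairs.
\end{proof}

For $\s=(r,s)$, the three families
\begin{equation}
P_0+rQ+s\,tw,\qquad P+r\,tw+sQ,\qquad \Gamma_0=P+w(rx_1-sx_2) \label{models}
\end{equation}
have Hessians linear in $(p,\s)$, and they are hyperbolic. Indeed,
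\[
D^2P=\begin{pmatrix}0&t&x_2&w\\ t&0&x_1&0\\ x_2&x_1&0&w\\ w&0&w&x_1+t\end{pmatrix},
\]
and $D^2P_0$ has the same first two rows. In each case a semidefinite Hessian $M$ has $M_{11}=M_{22}=M_{33}=0$. So its first three rows vanish, which forces $p=0$ and $\s=0$.

The next lemma passes from one family to another.

\begin{lemma}\label{Lbridge}
Let $u^0,u^1$ be families with two labels which are nondegenerate at $0$. Suppose that $u^j(\cdot,0)=K_j$ is a homogeneous cubic and $D_{\s}u^j(p,0)=O(|p|^2)$. Suppose also that $K_0,K_1$ are joined by a smooth path of homogeneous cubics $K_\lambda$ such that, for a fixed matrix $A$,
\begin{equation}
D^2K_\lambda(e)+bA\ \text{ is indefinite for all }(e,b)\neq0. \label{path}
\end{equation}
Then, for any small ball $\mathcal O$ about $0$, there is a family $u$ which equals $u^0$ outside $\mathcal O$, equals $u^1$ near $0$, and is nondegenerate on $\overline{\mathcal O}$. Moreover $u(\cdot,0)$ is hyperbolic on $\R^4$, $|D^2u(p,0)|\leq C|p|$, and $D^2u(p,0)+bA$ is indefinite for all $p\neq0$ and $b\in\R$. If the path is constant, then $u(\cdot,0)=K_0$.
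\end{lemma}

\begin{proof}
Let $q_j$ be the quadratic part of $D_{\s}u^j(\cdot,0)$. We may pass between $u^j$ and $K_j+\s\cdot q_j$ by a cut-off at a small scale. This changes nothing at $\s=0$ and changes $D_{\s}H(p,0)$ only slightly. So assume $u^j=K_j+\s\cdot q_j$.

By separation of convex sets, a subspace of $\mathcal S_4$ has only indefinite nonzero elements exactly when it is orthogonal to a positive definite matrix. By a partition of unity, choose positive definite $a_\lambda$, smooth in $\lambda$, orthogonal to $T_\lambda=\{D^2K_\lambda(e):e\in\R^4\}$, with $a_j$ also orthogonal to both components of $D^2q_j$ for $j=0,1$. The quotient $a_\lambda^\perp/T_\lambda$ has dimension five, so its independent pairs of vectors form a connected set. Hence $q_0$ and $q_1$ are joined by a path $q_\lambda$ for which $K_\lambda+\s\cdot q_\lambda$ is hyperbolic.

Given $\kappa>0$, take a function $\lambda(p)$ of $\log|p|$ which is $0$ outside $\mathcal O$ and $1$ near $0$, with $|p|^j|D^j\lambda|\leq\kappa$ for $j=1,2,3$. Set $u=K_{\lambda(p)}(p)+\s\cdot q_{\lambda(p)}(p)$. The terms of $H(p,0)$ which contain derivatives of $\lambda$ are $C\kappa$-Lipschitz. For $|p'|\leq|p|$ we also have $|p'||\lambda(p)-\lambda(p')|\leq\kappa|\delta p|$. Therefore
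\[
H(p,0)-H(p',0)=(D^2K_{\lambda(p)})(\delta p)+O(\kappa|\delta p|).
\]
Likewise $D_{\s}H(p,0)=D^2q_{\lambda(p)}+O(\kappa)$. For small $\kappa$, all the claims follow from Lemma \ref{Lbasic}(a).
\end{proof}

The equation will be obtained from the following variant of the extension argument in [NV1].

\begin{proposition}\label{PF}
Let $\mu>1$, and let $\K$ be relatively closed in $\mathcal S_4\setminus\{0\}$ with $\mu\K=\K$. Suppose that

(i) $\lambda_{\max}(A-B)\geq c|A-B|$ for all $A,B\in\K$;

(ii) near each of its points, $\K$ lies in a smooth submanifold whose nonzero tangent vectors are indefinite.

Then for every $r_0>0$ there is a smooth uniformly elliptic $F$, with bounded derivatives of every positive order, which vanishes on $\K\cap\{|M|\geq r_0\}$.
\end{proposition}

\begin{proof}
By (ii), near each point of $\K$ there is a smooth function which vanishes on $\K$ and has positive definite gradient. Patch these with a partition of unity invariant under $M\mapsto\mu M$. We get a smooth $G$ with $G(\mu M)=\mu G(M)$ and $G=0$ on $\K$. On some set $U_{\gamma_0}=\{\operatorname{dist}(M,\K)<\gamma_0|M|\}$, its gradient lies in $\mathcal A=\{C^{-1}I\leq a\leq CI\}$. Put $\mathcal M(M)=\max_{a\in\mathcal A}\operatorname{tr}(aM)$. By (i), after enlarging $C$ we have $\mathcal M(A-B)\geq|A-B|$ on $\K$.

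For $\gamma\ll\gamma_0$ it follows that $G(A)-G(B)\leq\mathcal M(A-B)$ for $A,B\in U_\gamma$. Indeed, if $|A-B|\leq\frac{\gamma_0}4\max\{|A|,|B|\}$, we integrate along the segment. Otherwise we compare with the nearest points of $\K$. Thus
\[
F_1(M)=\inf_{A\in U_\gamma}\,[G(A)+\mathcal M(M-A)]
\]
equals $G$ on $U_\gamma$, satisfies $F_1(\mu M)=\mu F_1(M)$, and has $DF_1\in\mathcal A$ almost everywhere.

Mollify $F_1$ at scale $\gamma'\mu^j$ on the shell $|M|\sim\mu^j$. Patch these mollifications with each other, and with $G$ near $\K$, by an invariant partition of unity. The resulting gradient is within $O(\gamma')$ of $\mathcal A$. The function is smooth outside $0$ and has the same homogeneity. One more mollification and cut-off inside $\{|M|<r_0\}$ gives $F$.
\end{proof}

\subsection{A plateau}

We need a function which is convex in $x_1$, concave in $x_2$, and zero near the origin.

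\begin{lemma}\label{Lplateau}
For $0<\theta\leq1/4$ there is a smooth family $\Pi_a(p)$, $1/2\leq a\leq2$, with the following properties.

(a) $\Pi_a=0$ for $|p|_\infty\leq3$, and $\Pi_a=aQ$ outside a fixed compact set. Also $0\leq f_i[\Pi_a]\leq(1+\theta/4)a$.

(b) $\partial_af_i[\Pi_a]\geq c\,|D_pf_i[\Pi_a]|$.

(c) $\Pi_a$ is independent of $w$ for $|w|\leq3$. For every $w$, the number $f_i[\Pi_a](y,w)$ lies between $f_i[\Pi_a](y,0)$ and $a$.

(d) If $f_1[\Pi_a]<1/4$ and $|x_2|\leq3$, then $f_2[\Pi_a]\leq f_1[\Pi_a]$. The same holds with the indices exchanged.

(e) The function $\psi(x)=\Pi_1(x,0,0)$ satisfies $\psi_{12}^2\leq C\min\{\psi_{11},-\psi_{22}\}$.
\end{lemma}

\begin{proof}
Choose an even $k\in C_0^\infty(\R)$ such that $k''=-1$ on $[0,4]$, $k''$ increases to $0$ on $[4,5]$, and $0\leq k''\leq\theta/4$ on $[5,\infty)$. Choose an even $\omega\in C_0^\infty(\R)$, nonincreasing on $[0,\infty)$ and equal to $1$ near $\operatorname{supp}k$, with $|\omega''|\max|k|\leq\theta/4$. Set
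\[
\Pi=Q+\omega(t)\omega(w)\,[k(x_1)\omega(x_2)-k(x_2)\omega(x_1)],\qquad \Pi_a(p)=a^{1-2/m}\,\Pi(a^{1/m}p),
\]
with $m\geq10$. Then
\[
f_1[\Pi]=1+\omega(t)\omega(w)\,[k''(x_1)\omega(x_2)-k(x_2)\omega''(x_1)],
\]
and at most one term in the bracket is nonzero. The formula for $f_2$ is symmetric. This gives (a) and (c).

Where $f_1[\Pi]<1/2$ we have $f_1[\Pi]=1-|k''(x_1)|\omega(x_2)\omega(t)\omega(w)$. If also $|x_2|\leq4$, then $f_2[\Pi]=1-\omega(t)\omega(w)$, which gives (d). The same formula gives $p\cdot Df_1\geq|Df_1|$ on $\{f_1<1/2\}$. Hence $mf_i+p\cdot Df_i\geq|Df_i|$ everywhere if $m$ is large, and (b) follows.

Finally, $\psi_{12}=k'(x_1)\omega'(x_2)-k'(x_2)\omega'(x_1)$. If the first term is nonzero, then the second vanishes, $-\psi_{22}\geq1/2$, and $\psi_{11}\geq1-\omega(x_2)\geq c\,\omega'(x_2)^2$. The other case is symmetric.
\end{proof}

As a first application, we compress a continuous label into the gaps of a discrete one. Let $\zeta_1\in C_0^\infty(\R^4)$ equal $1$ within distance $1$ of the supports of all $\Pi_a-aQ$. Let $\zeta_2$ be smooth, equal to $\zeta_1$ for $|p|_\infty\geq2$ and to $0$ for $|p|_\infty\leq1$. Set
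\[
S=P+r\,tw+\epsilon\,(Q-\Pi_{1-s/\epsilon})+s\,(N^{-3}\zeta_1\,tw+N^{-4}\zeta_2\,Q).
\]
Then $S=P+r\,tw+sQ$ outside a fixed ball, and $S=P+\epsilon Q+(r+N^{-3}s)\,tw$ on $B_1$.

\begin{lemma}\label{Lmerge}
For small $\epsilon$ there is $c>0$ such that, for all large $N$, the family $S$ is hyperbolic for $p\in\R^4$, $|s|\leq c$, and $r$ in any finite set with gaps at least $N^{-5/2}$.
\end{lemma}

\begin{proof}
An increment has the form $M=D^2P(\delta p)+\delta r\,Z+O(\epsilon|\delta p|+|\delta s|)$. Suppose it is semidefinite. Then $|\delta p|+|\delta r|\leq C|\delta s|$. So we may assume $\delta s>0$, and $|\delta p|<1$ if $c$ is small.

If both points have $|p|_\infty\leq3$, then
\[
M=D^2P(\delta p)+(\delta r+N^{-3}\delta s)Z+O(N^{-4}\delta s).
\]
Hence $|\delta r+N^{-3}\delta s|\leq CN^{-4}\delta s$. This is impossible, because $\delta r=0$ or $|\delta r|\geq N^{-5/2}$.

Otherwise both points have $|p|_\infty\geq2$. For $a=1-s/\epsilon$ we have $|\delta p|\leq C\epsilon|\delta a|$. If $\zeta_1\equiv1$ near both points, Lemma \ref{Lplateau}(b) gives $f_i(M)\geq N^{-4}\delta s>0$. If not, then $\Pi_a=aQ$ near both points, and $f_i(M)=(1+O(N^{-3}))\,\delta s>0$. In both cases $M$ is indefinite.
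\end{proof}

\subsection{Lewy rotation}

We rotate the gradient graph by a right angle in the first two coordinate planes, which amounts to a partial Legendre transform. Let $W(X,t,w)$, $X\in\R^2$, satisfy $f_i[W]\geq c>0$. The map $X\mapsto(W_1,-W_2)$ is strongly monotone, so $X\mapsto x=D_XW$ is a diffeomorphism of $\R^2$. Define $U(x,t,w)=x\cdot X-W$. Then $D_x^2U=(D_X^2W)^{-1}$, so that
\begin{equation}
f_1[U]=\frac1{W_{11}+W_{12}^2/|W_{22}|},\qquad f_2[U]=\frac1{|W_{22}|+W_{12}^2/W_{11}}. \label{inverse}
\end{equation}
As quadratic forms on $\R^2\times\R^2$,
\[
D^2U(\xi,e)=\max_{\xi_1'}\min_{\xi_2'}\,[\,2\xi\cdot\xi'-D^2W(\xi',e)\,].
\]
This correspondence between Hessians is an involution and reverses order. Its differential is minus a congruence. \emph{Hence the transform preserves hyperbolicity of families.}

\begin{lemma}\label{Lgain}
For every small $\eta>0$ there are smooth functions $U_\tau$ on $\R^4$, defined for small $\tau>0$, such that:

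(a) $U_\tau=Q+P$ outside $B_\eta$, and the family $U_\tau(x+w\s,t,w)$ is hyperbolic for $|p|\leq1/10$, $|\s|\leq1$.

(b) At each point of $B_\eta$, either $f_i[U_\tau]\geq2.1$, or $D^2U_\tau$ is within $10\eta$ of the segment $[1,3]J$.

(c) As $\tau\to0$, the functions $\hat U_\tau(p)=\tau^{-1}U_\tau(\tau x,\tau t,w)$ converge smoothly near $0$ to a function of the form $Q+P+O(|p|^4)$.

(d) $f_i[\hat U_\tau]\leq1$ everywhere. Outside any given ball about $0$ we have $f_i[\hat U_\tau]\leq1-c$ for all small $\tau$, with $c$ independent of $\tau$.
\end{lemma}

\begin{proof}
Step 1. We use parameters $\tau\ll\nu\ll h\ll\eta$, chosen from right to left. Let $\chi(t,w)=\chi_1(t/h)\chi_2(w/h)$, where $\chi_j\in C_0^\infty(-1,1)$ and $0\leq\chi_j\leq1$. We require $\chi_2=1$ near $0$, $\chi_1(0)=1$, and $\chi_1(\sigma)\leq1-\sigma^2$ on $[-1,1]$.

Let $\vartheta(z)$, $z\in\R^2$, increase from $\nu$ to $1$ as a slowly varying function of $\log|z|$. More precisely, $\vartheta=\nu$ on a disc containing the support of $\psi-Q$, $\vartheta=1$ for large $|z|$, and $|z|^j|D^j\vartheta|\leq\nu\vartheta$ for $j=1,2,3$. Put $\Psi=\vartheta Q+\nu(\psi-Q)$, and replace $\Psi$ by $\ell_0^2\Psi(z/\ell_0)$ with $\ell_0$ so small that $\Psi=Q$ for $|z|\geq\nu/2$. Then $\Psi=0$ for $|z|\leq\ell_0$, $0\leq f_i[\Psi]\leq1+C\nu$, and
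\begin{equation}
|\triangle\Psi|+|\Psi_{12}|+(\ell_0+|z|)|D^3\Psi|\leq C\nu,\qquad \Psi_{12}^2\leq C\nu\min_if_i[\Psi]. \label{Psi}
\end{equation}
With $z=X-(w^2/2,0)$, set
\[
g(z,t,w)=\frac{Q(z)+tz_1z_2+\chi\,(\Psi-Q)(z)}{1+t^2},\qquad W_0=g-\tfrac12tw^2-w\,\s\cdot X .
\]
For $\s=0$ and without the term in $\chi$, the transform of $W_0$ is $Q+P$. The last term of $W_0$ replaces $x$ by $x+w\s$ in the transform.

Step 2. We show that $W_0$ is hyperbolic for $|X|,|t|,|w|\leq1/4$ and $|\s|\leq1$. Constants in this step may depend on $h$, but not on $\nu$. Let $M$ be a semidefinite increment, and put
\[
\ell=\ell_0+\max\{|z|,|z'|\},\qquad d=|\delta t|+|\delta w|+|\delta z|/\ell .
\]
By (\ref{Psi}), $M_{11}+M_{22}=O(\nu d)$ and $M_{12}=\delta\big(t/(1+t^2)\big)+O(\nu d)$. (Use the mean value theorem if $|\delta z|\leq\ell/4$, and the pointwise bounds otherwise.) Since $M$ is semidefinite,
\[
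|M_{11}|+|M_{22}|+|\delta t|\leq C\nu d .
\]
Write $\ell_*=\min\{\ell,\nu\}$. At both points $\Psi-Q=O(\ell_*^2)$ and $D(\Psi-Q)=O(\ell_*)$. Hence
\begin{align*}
(M_{13},M_{23})&=A\,\delta z+O(\ell|\delta t|+\ell_*|\delta w|),\\
M_{33}&=O(\ell^2|\delta t|+\ell|\delta z|+\ell_*^2|\delta w|)=O(\ell^2d).
\end{align*}
Here $A$ is symmetric, with trace $O(\nu)$ and off-diagonal entry $(1-t^2)/(1+t^2)^2+O(\nu)$. So $|A\,\delta z|\geq c|\delta z|$. From $M_{i3}^2\leq M_{ii}M_{33}$ we obtain
\begin{equation}
|\delta z|\leq C\sqrt\nu\,\ell d+C\ell_*|\delta w|, \label{dz}
\end{equation}
and then $M_{33}=O(\sqrt\nu\,d)$. Next, $M_{44}=O(d)$, and $M_{34}=\delta(-w-wg_{1t}+g_{tw})$ with $|g_{1t}|\leq|z|+C\nu\leq1/2$. Thus $|M_{34}|\geq|\delta w|/2-C\sqrt\nu\,d$, and $M_{34}^2\leq M_{33}M_{44}$ gives $|\delta w|\leq C\nu^{1/4}d$. With (\ref{dz}) this yields $d\leq C\nu^{1/4}d$, so $d=0$. Now $M$ is the Hessian of $-w\,\delta\s\cdot X$ with $\delta\s\neq0$, which is indefinite. This is a contradiction.

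Step 3. Let $\Omega=\{|z|<\nu,\ |t|<h,\ |w|<h\}$. We have $(1+t^2)f_i[g]=1-\chi+\chi f_i[\Psi]\geq0$, and the set where $f_1[g]f_2[g]=0$ is a compact subset of $\Omega$. Take $\zeta\in C_0^\infty(\Omega)$ equal to $1$ near this set, and put
\[
W=W_0+\tau\zeta\,\Xi,\qquad \Xi=Q(z)\,(1+w^2+z_1^4+z_2^4).
\]
Then $\Xi_{11}=1+w^2+15z_1^4-6z_1^2z_2^2+z_2^4$, and symmetrically for $-\Xi_{22}$. Therefore
\begin{equation}
f_i[W]\geq f_i[g]+\tau(1+w^2+c|z|^4) \label{strict}
\end{equation}
in the interior of $\{\zeta=1\}$. Elsewhere in $\{|t|\leq1/4\}$ we have $f_i[W]\geq f_i[g]/2\geq c$. Let $U_\tau$ be the transform of $W$ at $\s=0$, extended by $Q+P$. It differs from $Q+P$ only on the image of $\Omega$. By bijectivity this image is the same as for the unperturbed map, so it lies in $B_{2h}$. Step 2 and Lemma \ref{Lbasic}(b) give (a).

In $\Omega$ we have $t^2\leq h^2(1-\chi)$. With (\ref{Psi}) and (\ref{strict}), this gives
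\[
W_{12}^2\leq Ch^2\min_if_i[W],\qquad |W_{11}+W_{22}|\leq h,\qquad W_{11}\leq1+h .
\]
All entries of $D^2W$ in the last two rows are $O(h)$. These constants are independent of $h$. If $W_{11}\leq2/5$, then (\ref{inverse}) gives $f_i[U_\tau]\geq2.1$. Otherwise $D^2U_\tau=J/W_{11}+O(h)$. Outside the image of $\Omega$ we have $D^2U_\tau=J+D^2P$. This proves (b).

Near the origin $\Psi=0$, $\zeta=1$, and $1-\chi=O(t^2)$. So $\tau^{-1}W(X,\tau t,w)$ converges smoothly to $\Xi+tz_1z_2-tw^2/2$. The transform of this limit is $Q+P+O(|p|^4)$, which proves (c).

The first claim in (d) follows from (\ref{inverse}) and (\ref{strict}). For the second, suppose that $\tau f_1[U_\tau]\to1$ along a sequence of points with $\tau\to0$. Then $W_{11}/\tau\to1$, so $z\to0$, $w\to0$ and $g_{11}=o(\tau)$. Hence eventually $\Psi=0$, $g_{22}=-g_{11}$, and $|W_{22}|/\tau\to1$. By (\ref{inverse}), $W_{12}=o(\tau)$, and so $t=o(\tau)$. Thus $(x/\tau,t/\tau,w)\to0$. The case of $f_2$ is the same.
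\end{proof}

\subsection{The building block}

Let $\bar p=(\bar x_1,\bar x_2,\bar t,\bar w)$ be a permutation of the coordinates with $\{\bar x_1,\bar x_2\}=\{t,w\}$. A bar indicates an object defined in these coordinates. The next proposition collects the results of this section.

\begin{proposition}\label{Pblock}
Fix $c_1,\eta\in(0,1)$, $C_1,R_1\geq1$ and $D\geq10$. There are $\rho>0$, $\Lambda\geq C_1+2$ and $R_2>R_1$ such that the following holds for every small $\tau$, for some $s_0=s_0(\tau)>0$, and for all large $N$.

Let $Tp$ be the point with barred coordinates $\rho(\tau x_1,\tau x_2,\tau t,w)$. Let $|\kappa|\leq s_0$, and let $\mathcal R\subset[-s_0,s_0]$ be a finite set with gaps at least $N^{-2}$. Then there is a family $B(p,r,s)$, hyperbolic on $\overline B_2\times\mathcal R\times[-s_0,s_0]$ and with Hessians bounded independently of $N$, and there is a ball $\mathcal O$ with $T\overline B_{R_2}\subset\mathcal O\subset B_1$, such that:

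(a) $B=P_0+rQ+s\,tw+\kappa wQ$ outside $\mathcal O$.

(b) At each point of $\mathcal O$, either $\bar f_i[B]\geq D$, or $D^2B$ is within $\eta$ of the segment $[0,2D]\bar J$.

(c) The function $\hat B(p)=\tau^{-1}\rho^{-3}B(Tp)-\Lambda Q(p)$, defined for $Tp\in\overline B_2$, has $f_i[\hat B]<c_1$. For $|p|\leq R_2$ it equals $P+s^+tw$, where $s^+=s^+(r,s)\in[-1,1]$. For $|p|\geq R_2$, the matrix $D^2\hat B+bZ+E$ is indefinite for all $b\in\R$ and $|E|\leq C_1$.
\end{proposition}

\begin{proof}
Step 1. Let $K_*=x_1x_2t+x_1x_2w+x_1tw+x_2tw$, which is invariant under permutations. Join $P_0$ to $K_*$, and $K_*$ to $\bar P$, by segments. We check (\ref{path}) with $A=\bar J$.

On the first segment, a semidefinite matrix of the form (\ref{path}) has $M_{11}=M_{22}=0$. On the second segment the same holds in the barred coordinates. In either case the first two rows vanish. If $\lambda$ is the coefficient of $K_*$, this says
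\[
e_1=e_2=e_3=-\lambda e_4,\qquad\lambda(e_1+e_3)=0,\qquad(1-\lambda)e_4+\lambda(e_2+e_3)=0 .
\]
Hence $e=0$, and then $b=0$.

Let $\Gamma(p,\s)=(Q+P)(x+w\s,t,w)-Q$. It is nondegenerate at $0$, by comparison with $\Gamma_0$ in (\ref{models}). By Lemma \ref{Lbridge}, join $P_0+rQ+s\,tw$ outside $\mathcal O$ to $D^3\Gamma(\bar p/D,\s)$ on a ball $B_{\rho_0}\subset\mathcal O$. Take $\mathcal O$ so small that the Hessians in it at $\s=0$ have norm below $\eta/2$.

Inside $B_{\rho_0}$, replace $\Gamma$ by $U_\tau(x+w\s,t,w)-Q$, where the tolerance in Lemma \ref{Lgain} is a very small $\eta'$. For $\rho_0\leq|p|\leq2$ and $\s=0$, the Hessians have norm less than $D$. They stay indefinite, with a fixed margin, after subtracting any element of $[0,2D]\bar J$. By Lemma \ref{Lgain}(b), they therefore differ from the modified Hessians by indefinite matrices. So the new family is hyperbolic on $\overline B_2$ at $\s=0$. It is nondegenerate there, and it satisfies (b) at $\s=0$ with room to spare.

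Step 2. We now modify the family near the origin. By Lemma \ref{Lbridge} with the constant path $P$ and $A=J$, join $\Gamma_0$ outside $B_1$ to $P+r\,tw+sQ$ near $0$. In the inner region insert $\rho_1^3S(p/\rho_1,\s/\rho_1)$, with $\rho_1$ small and with $S$ and a small $\epsilon$ as in Lemma \ref{Lmerge}. Call the result $Y$. Then
\[
Y=P+\epsilon\rho_1Q+(r+N^{-3}s)\,tw\quad\text{on }B_{\rho_1}.
\]
At $\s=0$, $Y$ is independent of $N$, $|D^3Y-D^3P|\leq C\epsilon$, and $f_i[Y]\leq\epsilon\rho_1$.

By Lemma \ref{Lgain}(c), fix a ball $\mathcal N$ about $0$ on which $|D^3\hat U_\tau-D^3P|\leq\epsilon$ for small $\tau$. Consider
\[
G(p,\s)=\sigma^{-3}\hat U_\tau(\sigma x+\sigma^2w\s,\sigma t,\sigma w)-\sigma^{-1}Q .
\]
Near the origin, this is the family of Step 1 after a linear change of variables and labels, multiplication by a constant, and subtraction of a multiple of $Q$. We extend $G$ so that this remains true on the whole domain of that family. If first $\tau\to0$ and then $\sigma\to0$, then $G\to\Gamma_0$ smoothly on compact sets.

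Let $\zeta$ be smooth, equal to $0$ on $B_1$ and to $1$ outside $B_2$. Replace $G$ by $\tilde G=Y+\zeta(G-\Gamma_0)$. Fix $\sigma$ small. Then for all small $\tau$, $\tilde G$ is nondegenerate on $1\leq|p|\leq2$. Moreover, by Lemma \ref{Lgain}(d), at $\s=0$ we have
\begin{equation}
\begin{gathered}
|D^3\tilde G-D^3P|\leq C\epsilon\ \text{ in }\sigma^{-1}\mathcal N,\qquad f_i[\tilde G]\leq-c/\sigma\ \text{ outside }\sigma^{-1}\mathcal N,\\
f_i[\tilde G]\leq\epsilon\rho_1\ \text{ everywhere},
\end{gathered}\label{tail}
\end{equation}
with $c$ independent of $\sigma$ and $\tau$. It follows that $\tilde G(\cdot,0)$ is hyperbolic. Pairs in $\sigma^{-1}\mathcal N$ are covered by the first inequality. Pairs outside $B_2$ are covered by Step 1. For a point in $B_2$ and a point outside $\sigma^{-1}\mathcal N$, use the second inequality.

Step 3. Undo the change of variables. Add the term $\kappa wQ$, multiplied by a smooth function which is $0$ on $B_{\rho_0}$ and $1$ outside $\mathcal O$. This defines $B$. It satisfies (a) and, for small $\tau$ and $s_0$, also (b); note that $\bar f_i[B]\approx D/\tau$ where Step 2 made changes.

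The dependence on $N$ is confined to the support of the inserted copy of $S$. Near that support, Lemma \ref{Lmerge} applies for large $N$, since the labels have only been rescaled by a constant. Elsewhere the family with $\kappa=0$ is nondegenerate. By Lemma \ref{Lbasic}(b) and (c), $B$ is hyperbolic for some $s_0$ independent of $N$.

Finally put $\rho=D\sigma\rho_2$, $R_2=\rho_1/\rho_2$ and $\Lambda=(\sigma^{-1}-\tau\sigma^{-1}+\epsilon\rho_1)/\rho_2$, with $\rho_2$ small. Then
\[
\hat B(p)=\rho_2^{-3}\tilde G(\rho_2p)-\epsilon\rho_1\rho_2^{-1}Q
\]
when $\kappa=0$. (The term $-\tau\sigma^{-1}$ comes from the subtraction of $Q$ in Step 1. Thus $\Lambda$ converges as $\tau\to0$, and only the bound $\Lambda\geq C_1+2$ is asserted uniformly in $\tau$.) By (\ref{tail}) and Lemma \ref{Lbasic}(a) for $P+b\,tw$, statement (c) holds at $\s=0$, $\kappa=0$ with room to spare, once $\rho_2$ is small independently of $\tau$. Decreasing $s_0$ completes the proof.
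\end{proof}

\section{Proof of Theorem 1.2}

The constants are chosen in the order $\theta$, $\varepsilon$, $D$, $\eta$, $\tau$, $s_0$, $L$, and finally $N$.

Step 1. We define the oscillating function. Fix $\zeta_0\in C_0^\infty(\R^3)$ equal to $1$ on $B_1$, and let $\theta=1/(4\max|D^2(\zeta_0Q)|)$. Take $\Pi_a$ from Lemma \ref{Lplateau}, and take $R$ such that $\Pi_a=aQ$ for $|y|\geq R$. Let $\zeta(y)=\zeta_0(y/(R+4))$. Let $\chi(y)$ be a cut-off which equals $1$ for $|y|\leq R+2$ and $0$ for $|y|\geq R+3$. Choose a smooth $a(w)\in[1-2\theta,1]$ with
\[
a=1-\theta+\theta w\ \text{ for }|w|\leq\tfrac12,\qquad a=1\ \text{ for }|w|\geq1 .
\]
Put $\Phi=Q+\zeta\,(\Pi_{a(w)}-Q)$. Then $\Phi-Q$ has compact support and $f_i[\Phi]\geq0$. For $|y|\geq R$ we have $f_i[\Phi]\geq1/2$.

Take $\beta,\beta_1\in C_0^\infty(-5,5)$ such that $\beta(\xi)=\xi$ on $[-3,3]$, $\beta'<1$ elsewhere, and $\beta_1(\xi)=\xi^2/2$ on $[-4,4]$. Let $w_j=10j/N$, for those integers $j$ with $|w_j|\leq\varepsilon^2$, and let $\xi_j=N(w-w_j)$. Define the vector valued function
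\[
v(w)=\frac1N\sum_j\Big[\big(\beta_1(\xi_j),\beta(\xi_j),0\big)-\varepsilon^{-2}\big(w_j\beta(\xi_j)+N^{-1}\beta_1(\xi_j)\big)(1,0,1)\Big].
\]
For large $N$ it is supported in $|w|<1/8$, and $N|v|+|v'|+N^{-1}|v''|\leq C$ with $C$ independent of $\varepsilon$. Set
\[
A(p,s)=P+s\,tw+\varepsilon\big[Q-\Phi-N^{-2}(a(w)-1)\zeta Q\big]+\varepsilon^2\chi(y)\,y\cdot v(w).
\]
Choose $R_1$ so that $A=P+s\,tw$ for $|p|\geq R_1-1$. Let $\mathcal W=\{|y|\leq R+3,\ |w|\leq1/8\}$, which contains the support of the last term. On $\mathcal W$ we have $f_i[\Phi]\leq(1+\theta/4)(1-7\theta/8)\leq1-\theta/2$. Therefore, with $c_1=\varepsilon\theta/4$ and some $C_1\geq1$ independent of $N$,
\begin{equation}
\begin{gathered}
f_i[A]\leq\varepsilon+C/N\ \text{ everywhere},\qquad f_i[A]\geq c_1\ \text{ on }\mathcal W,\\
|D^2A-sZ|\leq C_1\ \text{ on }\overline B_{R_1}\setminus\mathcal W .
\end{gathered}\label{dich}
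\end{equation}

Step 2. We show that $A$ is hyperbolic on $\R^4\times\R$ for small $\varepsilon$ and all large $N$. Without its last term, $A$ differs from $P+s\,tw$ by a function of $p$ with third derivatives $O(\varepsilon)$. So we need only consider a semidefinite increment $M$ with $p\in\mathcal W$. Its upper left $3\times3$ block is
\[
D^2(x_1x_2t)(\delta y)+O(\varepsilon|\delta y|+\varepsilon|\delta a|+\varepsilon^2|\delta v|).
\]
Here we used Lemma \ref{Lplateau}(c) for $|w'|\leq1$, and $|\delta a|\geq\theta/2$ for $|w'|\geq1$. A nonzero matrix with zero diagonal is indefinite, so
\begin{equation}
|\delta y|\leq C\varepsilon|\delta a|+C\varepsilon^2|\delta v|. \label{dy}
\end{equation}

Case 1. $|w'|\leq1/2$ or $|\delta a|\geq1/N$. Then $|\delta v|\leq C|\delta a|$, so $|\delta y|\leq C\varepsilon|\delta a|<1$. Suppose that $\delta a\neq0$.

If $|y|>R+1$, then $\Phi=aQ$ near both points, and $f_i(M)=-\varepsilon\,\delta a\,(1+O(\varepsilon))$.

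If $|y|\leq R+1$, then $\chi=\zeta=1$ near both points, so the last term of $A$ does not contribute to $f_i(M)$. The increment of $f_i[\Phi]$ is zero or has the sign of $\delta a$. For $|w'|\leq1$ this is Lemma \ref{Lplateau}(b). For $|w'|\geq1$ it follows from parts (b) and (c) of that lemma, because $f_i[\Phi](p)<1=a(w')$. The term with $N^{-2}$ makes the sign strict.

In both situations $f_1(M)f_2(M)>0$, a contradiction. So $\delta a=0$, and hence $p=p'$. Then $M=\delta s\,Z$ is indefinite, again a contradiction.

Case 2. $|w'|>1/2$ and $|\delta a|<1/N$. Now (\ref{dy}) gives $|\delta y|\leq C\varepsilon/N$. Hence $M_{11}=O(\varepsilon/N)$ and $M_{44}=O(N)$. On the other hand $|M_{14}|\geq3/8-C\varepsilon$. This contradicts $M_{14}^2\leq M_{11}M_{44}$.

We now fix $\varepsilon$.

Step 3. Let $L\geq10$ and $t_k=kL\varepsilon^2/N$, with $k$ an integer and $|t_k|\leq1$. Put
\[
p_{jk}=(0,0,t_k,w_j),\qquad \mathcal E=\operatorname{diag}(1,1,\varepsilon^2/N,1/N).
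\]
The \emph{cells} are the disjoint sets $p_{jk}+\mathcal E\overline B_2$. On them $\Phi=0$ and $\chi=\zeta=1$. A direct computation gives, for $|p|\leq2$ and up to an affine function,
\begin{equation}
\frac N{\varepsilon^2}A(p_{jk}+\mathcal Ep,s)=q+kL\,x_1x_2+\Big[P_0+r_jQ+\frac sN\,tw+\kappa wQ\Big], \label{cell}
\end{equation}
where
\[
q=\frac N\varepsilon\Big(1+\frac\theta{N^2}\Big)Q+x_2w,\qquad r_j=-\frac{\theta w_j}{\varepsilon N},\qquad\kappa=-\frac\theta{\varepsilon N^2}.
\]
The $r_j$ tend to $0$ with $1/N$, and their gaps are at least $N^{-2}$.

We call $N\varepsilon^{-2}\mathcal EM\mathcal E-D^2q$ the expression of a matrix $M$ in \emph{cell units}. In these units, the entries $33$ and $44$ of $D^2A$ on $\overline B_{R_1}$ are bounded in absolute value by $D-1$, for some $D\geq10$ independent of $N$.

\emph{Claim.} There is $\eta>0$, independent of $L$, such that the following holds for large $N$. Let $p\in\overline B_{R_1}$ lie in no cell with second index $k$, and let $H$ be $D^2A(p,s)$ in cell units. Then
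\[
M=H-kL\,D^2(x_1x_2)-bD^2(t^2-w^2)/2-E
\]
is indefinite for all $|b|\leq2D$ and $|E|\leq\eta$.

Suppose that $M\geq0$. For large $N$ we have $f_i(M)=-N\varepsilon^{-1}f_i[\Phi]+O(\eta)$; if $|y|>R$, there is a further term $O(1)$, which is negligible since $f_i[\Phi]\geq1/2$ there. Hence $|y|\leq R$, $f_1[\Phi]=O(\eta/N)$, and $M_{11}=O(\eta)$. As $M_{33}$ and $M_{44}$ are bounded, $M_{13},M_{14}=O(\sqrt\eta)$. Now $M_{13}=x_2+O(\varepsilon)+O(\eta)$, so $|x_2|\leq1$. By Lemma \ref{Lplateau}(d), $M_{22}=O(\eta)$ as well. Thus the first two rows of $M$ are $O(\sqrt\eta)$. If $M\leq0$, we reach the same conclusion by starting from the second row.

The entries $13$, $23$, $12$ and $14$ now show that $x_2$, $x_1$, $t-t_k$ and $w$ are $O(\varepsilon)+O(\sqrt\eta)$. In particular $\Phi=0$ near $p$. Reading the entries again, we find
\[
|x|+N\varepsilon^{-2}|t-t_k|+\Big|1-\sum_j\beta'(\xi_j)\Big|=O(\sqrt\eta),
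\]
where the last term comes from $M_{24}$. For small $\eta$ this forces $|\xi_j|\leq4$ for some $j$. Then
\[
M_{14}=\xi_j+\varepsilon^{-2}w_j(1-\beta'(\xi_j))+O(\eta),
\]
so $\xi_j=O(\sqrt\eta)$. Hence $p$ lies in the cell $(j,k)$, and the claim is proved.

Step 4. We insert the building blocks. Fix one of the permutations $\bar p$ allowed in Proposition \ref{Pblock}, and apply that proposition with the constants above and a small $\tau\leq\rho/D$. Let $s\in I=[-s_0N,s_0N]$. In each cell with $|k|\leq c_2N$, replace the bracket in (\ref{cell}) by $B(p,r_j,s/N)$. The constant $c_2>0$ is fixed below. Call the resulting smooth family $V(p,s)$.

In the cells we have $f_i[V]=\varepsilon+O(1/N)$. So $V$ still satisfies (\ref{dich}).

We check that $V$ is hyperbolic on $\R^4\times I$. By Step 2, we may assume that $p$ lies in the modified part of a cell $(j,k)$. There are four possibilities for $p'$.
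\begin{itemize}
\item $p'$ lies in a cell with the same $k$. Then we use the hyperbolicity of $B$.
\item $p'$ lies in a cell with a different $k$. In cell units the difference is $\delta k\,L\,D^2(x_1x_2)$ plus a matrix bounded independently of $L$ and $N$, apart from the entry $34$, which is at most $2s_0$ before the insertion. We fix $L$ so large that this is indefinite.
\item $p'\in\overline B_{R_1}$ lies in no cell. We use Proposition \ref{Pblock}(b). In its first alternative the difference has $\bar f_i\geq1$ in cell units. In the second, the claim applies.
\item $|p'|>R_1$. Then the difference has $f_i=\varepsilon+O(1/N)>0$.
\end{itemize}

Call the sets $p_{jk}+\mathcal ETB_{R_1}$ the \emph{children} of $B_{R_1}$. For a matrix $M$ with expression $M^c$ in cell units, put
\begin{equation}
M^+=\tau^{-1}\rho^{-3}\,T^{\mathsf T}M^cT-\Lambda J. \label{plus}
\end{equation}
Under $T$, the monomial $x_1x_2$ becomes $\rho^2\tau\,tw$. So on $p_{jk}+\mathcal ETB_{R_2}$, the matrix $(D^2V)^+$ is the Hessian of
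\begin{equation}
P+(s^++kL/\rho)\,tw. \label{child}
\end{equation}
We choose $c_2$, independent of $N$, so small that $|t_k|\leq1$ and that the label in (\ref{child}) lies in $I$. There are then at least $cN^2$ children. Their positions do not depend on $s$.

Outside the modified cells, the entries $33$ and $44$ of $(D^2V)^c$ on $\overline B_{R_1}$ are at most $D$ in absolute value. Hence $f_i((D^2V)^+)\leq\tau D/\rho-\Lambda\leq-C_1-1$ there. Together with Proposition \ref{Pblock}(c), this gives the following for every Hessian $M$ of $V$ on $\overline B_{R_1}\times I$:
\begin{equation}
f_i(M^+)<c_1; \label{top}
\end{equation}
and, unless $M$ is taken in one of the sets $p_{jk}+\mathcal ETB_{R_2}$,
\begin{equation}
M^++bZ+E\ \text{ is indefinite for all }b\in\R,\ |E|\leq C_1. \label{far}
\end{equation}

Step 5. We iterate. Number the axes of $\R^4$ by $1,2,3,4$. In generation $g\geq0$, let $(x_1,x_2,t,w)$ run along the axes
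\[
(1,2,3,4),\quad(3,4,1,2),\quad(1,2,4,3),\quad(3,4,2,1),
\]
according to $g$ modulo $4$. Let $V_g$ be the family of Step 4 for the permutation from generation $g$ to generation $g+1$. We use the same $\tau,s_0,L,c_2,N$ for the four permutations.

Put $u_0=V_0(\cdot,0)$ on $\overline B_{R_1}$. In each child of generation $g+1$, the function $u_g$ is a quadratic polynomial plus a rescaled copy of $P+s\,tw$ with $s\in I$. Define $u_{g+1}$ by replacing this copy with $V_{g+1}(\cdot,s)$. Each $u_g$ is smooth.

In four generations, each axis plays the role of $t$ once, of $w$ once, and of an $x_i$ twice. Hence the product of the four maps $\mathcal ET$ is a dilation by
\[
\varrho=\varepsilon^2N^{-2}\tau^3\rho_*,
\]
where $\rho_*$ is the product of the four values of $\rho$. The amplitude is multiplied by $\varepsilon^8N^{-4}\tau^4\rho_*^3$. So Hessians are multiplied by
\[
\mu=\varepsilon^4\rho_*\tau^{-2}.
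\]
This number does not depend on $N$, and $\rho_*$ does not depend on $\tau$. We fix $\tau$ so that $\mu>1$.

For large $N$ we have $\mu\varrho<1$ and $|D(u_{g+1}-u_g)|\leq C(\mu\varrho)^{g/4}$. Thus $u_g\to u$ in $C^1$. Let $\Sigma$ be the set of points which lie in a child of every generation. Locally outside $\Sigma$ the sequence is eventually constant, so $u$ is smooth there. The set $\Sigma$ is the attractor of at least $cN^8$ similarities of ratio $\varrho$ with disjoint images. By [H],
\[
\dim_{\mathcal H}\Sigma\geq\frac{8\log N-C}{2\log N+C}>d
\]
for large $N$.

Step 6. We study the set of Hessians. For a matrix $M$, let $M^{(g)}$ be the result of applying the first $g$ of the maps (\ref{plus}). Let $\K_g$ be the compact set of those $M$ for which $M^{(g)}=D^2V_g(p,s)$, with $s\in I$ and with $p\in\overline B_{R_1}$ outside the children. Every Hessian of $u$ outside $\Sigma$ belongs to some $\K_g$. By periodicity, there is a matrix $M_*$ such that
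\[
\K_{g+4}-M_*=\mu(\K_g-M_*).
\]
We show that distinct elements $M\in\K_g$ and $M'\in\K_{g'}$, where $g'\leq g$, have an indefinite difference. For $g'=g$ this was proved in Step 4.

Let $g'=g-1$. If $M'$ comes from one of the sets $p_{jk}+\mathcal ETB_{R_2}$, then by (\ref{child}) the matrix $M'^{(g)}$ is a Hessian of $V_g$ at a point outside $B_{R_1}$. So Step 4 applies. Otherwise we use the alternative in (\ref{dich}). If $f_i(M^{(g)})\geq c_1$, the difference is indefinite by (\ref{top}). If $|M^{(g)}-sZ|\leq C_1$, it is indefinite by (\ref{far}). In particular, $\K_{g-1}$ and $\K_g$ meet only in the first of these situations. Near a common point, both therefore lie in the image of the Hessian map of $V_g$.

Let $g'\leq g-2$. The directions $x_1,x_2$ agree in generations $g-2$ and $g$. Applying (\ref{plus}) twice, we find for every matrix $M$ that
\begin{equation}
f_i(M^{(g-2)})=\varepsilon(1+\theta N^{-2})+b_i\big(\Lambda+f_i(M^{(g)})\big), \label{two}
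\end{equation}
where $\Lambda$ belongs to generation $g-1$. The constants $b_i>0$ are independent of $N$, since the first map contributes a factor $1/N$ and the second a factor $N$. Hence, for large $N$, the inequality $f_i(M^{(g-2)})\leq\varepsilon+C/N$ implies $f_i(M^{(g)})\leq1-\Lambda$. By (\ref{dich}), (\ref{top}) and induction on $g$, we conclude that
\begin{equation}
f_i(M'^{(g)})\leq-C_1-1\quad\text{for }M'\in\K_{g'},\ g'\leq g-2. \label{sep}
\end{equation}
On the other hand $f_i(M^{(g)})\geq-C_1$ by (\ref{dich}). We now fix $N$. Then $M-M'$ has a diagonal entry above $c\mu^{g/4}$ and one below $-c\mu^{g/4}$, while $|M-M'|\leq C\mu^{g/4}$.

In particular $\K_g$ and $\K_{g+4}$ are disjoint, so $M_*$ lies in no $\K_g$. Let
\[
\K=\bigcup_{j\in\mathbb Z}\mu^j\big(\K_0\cup\dots\cup\K_3-M_*\big).
\]
Near each of its points, $\K$ lies in the image of one hyperbolic Hessian map. This is hypothesis (ii) of Proposition \ref{PF}. Hypothesis (i) was just proved for generations at distance at least two. For equal or adjacent generations it follows from compactness, (ii), and periodicity. After translating by $M_*$, Proposition \ref{PF} gives a smooth uniformly elliptic $F$, with bounded derivatives of every positive order, such that $F(D^2u)=0$ outside $\Sigma$.

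Step 7. Suppose that a $C^2$ function $\varphi$ touches $u$ from above at $p_0\in\Sigma$. We may assume that the touching is strict. Then $u_g-\varphi$ has local maxima at points $p_g\to p_0$, so the matrices $D^2u_g(p_g)$ are bounded from above.

Let $m_g\leq g$ be the last generation having a child which contains $p_g$. Then $m_g\to\infty$, and $D^2u_g(p_g)^{(m_g)}$ is a Hessian of $V_{m_g}$ on $B_{R_1}$. Comparing with a fixed element of $\K_0$ by (\ref{dich}) and (\ref{sep}), we see that $D^2u_g(p_g)$ has a diagonal entry at least $c\mu^{m_g/4}-C$. This is a contradiction. Touching from below is excluded in the same way.

So the viscosity inequalities are vacuous on $\Sigma$, and $u$ is a viscosity solution in $B_{R_1}$. A second order Taylor expansion at a point would provide a touching paraboloid there, so $u$ is twice differentiable at no point of $\Sigma$. Finally, $u=P$ near $\partial B_{R_1}$. The function $u(R_1p)/R_1^2$ has all the properties in Theorem \ref{T2}. \qed

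\section{Proof of Theorem 1.1}

Let $n>4$. Take $F$, $u$ and $\Sigma$ from Theorem \ref{T2}, with $\dim_{\mathcal H}\Sigma>d-n+4$. For $M\in\mathcal S_n$ with upper left $4\times4$ block $M'$, put
\[
\tilde F(M)=F(M')+\sum_{i>4}M_{ii}.
\]
This operator is smooth and uniformly elliptic, with bounded derivatives of every positive order.

Regard $u$ as a function on $B_1\subset\R^n$ which does not depend on the last $n-4$ variables. It is a smooth solution of $\tilde F(D^2u)=0$ outside $\tilde\Sigma=(\Sigma\times\R^{n-4})\cap B_1$. A $C^2$ function touching it at a point of $\tilde\Sigma$ would restrict to one touching the four dimensional solution at a point of $\Sigma$. Hence $u$ is a viscosity solution, and it is twice differentiable at no point of $\tilde\Sigma$. Since $\dim_{\mathcal H}\tilde\Sigma\geq\dim_{\mathcal H}\Sigma+n-4>d$, the proof is complete. \qed

\end{document}
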